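\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,tabularx}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{keythm}{Theorem}
\renewcommand{\thekeythm}{\Alph{keythm}}
\newtheorem{keycor}[keythm]{Corollary}
\newtheorem{keyconj}[keythm]{Conjecture}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{eg}[prop]{Example}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OB}{\mathrm{OB}}
\newcommand{\Symp}{\mathrm{Symp}_c}
\newcommand{\Diff}{\mathrm{Diff}^+}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{On the cosphere bundles of exotic spheres}
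\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This article studies how much of the smooth structure of a homotopy sphere is
remembered by the contact structure on its cosphere bundle. We prove that in
even dimensions $n\geq 6$ the cosphere bundle depends only on the class of the
sphere in $\Theta_n/2\Theta_n$. In particular there are exotic spheres, the
first of dimension $10$, whose cosphere bundles are contactomorphic to that of
the standard sphere, although the cotangent bundles are not symplectomorphic.
The proof uses the periodicity of the round geodesic flow to show that a Dehn
twist depends additively on its parametrisation, up to an error supported in a
ball. The error is then removed with the help of a loose Legendrian. As
applications, we obtain periodic Reeb flows over exotic spheres, as well as
exotic Stein fillings of the link of the ordinary double point.
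\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Scope of the paper and main results}

This paper concerns the cosphere bundle $S^*M=(T^*M\setminus 0)/\R_{>0}$ of a
closed manifold $M$, with its canonical contact structure. Diffeomorphic
manifolds have symplectomorphic cotangent bundles and contactomorphic cosphere
bundles. A long-standing question, usually attributed to Arnold, asks whether
either implication can be reversed. The basic test case is provided by the group
$\Theta_n$ of oriented homotopy $n$-spheres under connected sum.

\begin{eg}\label{eg:ten}
Let $\Sigma^{10}$ be an element of order three in $\Theta_{10}\cong\Z/6$. The
disc cotangent bundles of $\Sigma^{10}$ and $S^{10}$ are both obtained from a
ball by attaching one Weinstein handle along the Legendrian unknot, and only the
parametrisation of the unknot differs. The symplectic question is whether the
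resulting domain remembers this parametrisation. The contact question is whether
its boundary does.
\end{eg}

On the symplectic side a good deal of rigidity is known. Abouzaid \cite{Abo12}
found the first exotic spheres whose cotangent bundles are non-standard, in
dimensions $n\equiv1 \bmod 4$, and Ekholm, Kragh and Smith \cite{EKS16} extended
his result to the other odd dimensions. More recently, Porcelli and Smith
\cite{PS24} and Abouzaid, \'Alvarez-Gavela, Courte and Kragh \cite{AACK,AG26}
obtained constraints in all dimensions. These show, for instance, that
$T^*\Sigma^{10}$ is not symplectomorphic to $T^*S^{10}$.

All of these arguments begin with the zero section, which the contact boundary
does not contain. In a related setting nothing is lost by passing to the
boundary: the Legendrian conormal torus is a complete invariant of knots
\cite{She19,ENS18}. To our knowledge, however, the literature does not decide
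for any exotic sphere whether its cosphere bundle is standard. Our main result
answers the contact question in the negative.

\begin{keythm}\label{thm:main}
Let $n\geq6$ be even and let $\Sigma,\Sigma'\in\Theta_n$ satisfy
$\Sigma-\Sigma'\in2\Theta_n$. Then $S^*\Sigma$ and $S^*\Sigma'$ are
contactomorphic. In particular, if $\Sigma$ has odd order, then $S^*\Sigma$ is
contactomorphic to $S^*S^n$.
\end{keythm}

Thus the two domains of Example \ref{eg:ten} are different fillings of the same
contact manifold, namely the link of the ordinary double point. The number of
such fillings is unbounded as the dimension varies.

\begin{keycor}\label{cor:fillings}
Let $n\geq6$ be even and let $r_n$ be the largest odd divisor of $|\Theta_n|$.
Then $S^*S^n$ has at least $(r_n+1)/2$ Stein fillings which are disc cotangent
bundles of homotopy spheres and whose completions are pairwise
non-symplectomorphic. If $p$ is an odd prime and $n=2p^2-2p-2$, then
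$r_n\geq p$.
\end{keycor}

A second consequence concerns periodic Reeb flows. The compact rank one
symmetric spaces are the only simply connected manifolds known to carry a metric
with all geodesics closed (see \cite{RW17}). The Bott--Samelson theorem
restricts the cohomology of any other example, and Frauenfelder, Labrousse and
Schlenk \cite{FLS15} extended it to Reeb flows on cosphere bundles. In that
generality the conclusion cannot be improved to a diffeomorphism.

\begin{keycor}\label{cor:zoll}
Let $n\geq6$ be even and $\Sigma\in2\Theta_n$. There is a fibrewise star-shaped
hypersurface in $T^*\Sigma$ whose Reeb flow is smoothly conjugate to the
geodesic flow of the round $n$-sphere. In particular, all of its orbits are
closed and have the same minimal period.
\end{keycor}

\begin{rem}
We do not claim that the hypersurface is fibrewise convex, so the corollary does
not produce a Finsler metric.
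\end{rem}

Theorem \ref{thm:main} says nothing in odd dimensions, nor about the exotic
$8$-sphere, which is not divisible by two. For even $n$ we expect it to be
sharp, but we do not prove this.

\begin{keyconj}
Let $n\geq 6$ be even. If $S^*\Sigma$ and $S^*\Sigma'$ are contactomorphic, then
$\Sigma-\Sigma'\in2\Theta_n$.
\end{keyconj}

\subsection{Main ideas and proof strategies}

\subsubsection{Additivity of the Dehn twist}
Let $\tau$ be the Dehn twist of $T^*S^{n-1}$, and let $\tau^\varphi$ be its
conjugate by the lift of an orientation-preserving diffeomorphism $\varphi$ of
$S^{n-1}$. These reparametrised twists were studied by Dimitroglou Rizell and
Evans \cite{DRE15}, who answered a question of Seidel \cite{Sei14} by showing
that $\tau^\varphi$ need not be isotopic to $\tau$. If $\Sigma_\varphi$ is the
sphere glued from two discs by $\varphi$, then $S^*\Sigma_\varphi$ is the
contact open book $\OB(\tau^\varphi\tau)$.

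The twist is built from the periodic geodesic flow, which at half its period is
the antipodal map. For even $n$ this makes $\tau$ central in the symplectic
mapping class group. By letting the angle of rotation vary very slowly, we then
prove a relation
\begin{equation}\label{eq:intro}
 \tau^{\varphi\psi}\,\tau=b\cdot\tau^\varphi\,\tau^\psi,
 \qquad b\text{ supported in a small ball}.
\end{equation}
The left-hand side is the monodromy for $\Sigma_\varphi+\Sigma_\psi$, whereas
$\tau^\varphi\tau^\psi$ is conjugate to the monodromy for
$\Sigma_\varphi-\Sigma_\psi$. What remains is to dispose of $b$.

\subsubsection{Absorbing the error}
We do not know whether $b$ is isotopic to the identity, but we show that it has
no effect on the open book. It is the commutator of the lift of $\varphi$ with
$c=\tau^\psi\tau^{-1}$. We cut $\R^{2n-1}$ open near a loose Legendrian sphere
and reglue it by $c$. By Murphy's $h$-principle \cite{Mur12}, the result is
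insensitive to the parametrisation of the sphere, and so it absorbs $b$. On the
other hand, the slow rotation ensures that the regluing traps no Reeb orbits, so
the result is just $\R^{2n-1}$ again. Hence a Darboux ball absorbs $b$.

The argument applies to any number of twists. Theorem \ref{thm:main} is the case
$m=2$ of the following statement.

\begin{keythm}\label{thm:general}
Let $n\geq6$ be even, $m\geq 1$ and
$\varphi_1,\dots,\varphi_m\in\Diff(S^{n-1})$. Up to contactomorphism, the open
book $\OB(\tau^{\varphi_1}\cdots\tau^{\varphi_m})$ depends only on $m$ and on
the class of $\Sigma_{\varphi_1}+\dots+\Sigma_{\varphi_m}$ in
$\Theta_n/m\Theta_n$.
\end{keythm}

\subsection{Organisation of the paper}
Section \ref{sec:background} sets up Dehn twists, regluing and open books. Part
\ref{part:twists} proves the relation \eqref{eq:intro}. Part \ref{part:absorb}
removes the error term and completes the proofs of Theorems \ref{thm:main} and
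\ref{thm:general}. Part \ref{part:examples} contains the corollaries and some
examples.

\section{Background}\label{sec:background}

\subsection{Setup, conventions and notations}
Throughout, $n\geq6$ is even and $k=n-1$. Contact structures are cooriented, and
contact maps preserve coorientations. Legendrian spheres are always
\emph{parametrised}, and a Legendrian isotopy is a path of embeddings.

By theorems of Smale and Cerf \cite{Sma61,Cer70}, the assignment
$\varphi\mapsto\Sigma_\varphi=D^n\cup_\varphi D^n$ gives an isomorphism
$\pi_0\Diff(S^k)\cong\Theta_n$. This group is finite and abelian \cite{KM63}.
Each of its elements has a representative supported in any prescribed open disc
of $S^k$.

\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabularx}{0.95\linewidth}{@{}lX@{}}
\toprule
\textbf{Notation} & \textbf{Meaning}\\
\midrule
$(W,\lambda)$ & The cotangent bundle $T^*S^k$ with $\lambda=y\,dx$\\
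$\pr$, $|w|$ & The projection $W\to S^k$, and the round norm of $w\in W$\\
$d_q$ & The latitude function $d_q(w)=\dist(q,\pr(w))$, for $q\in S^k$\\
$\Symp(W)$, $\Gamma$ & The compactly supported symplectomorphisms of $W$, and
 the group of their compactly supported isotopy classes\\
$\varphi_*$, $f^\varphi$ & The $\lambda$-preserving lift of
 $\varphi\in\Diff(S^k)$ to $W$, and $\varphi_*f\varphi_*^{-1}$\\
$S_f$ & The compactly supported function with $f^*\lambda-\lambda=dS_f$\\
$\cong_c$ & A contactomorphism between two modifications of a contact manifold
 which is the identity outside a compact set\\
\bottomrule
\end{tabularx}
\end{center}

The function $S_f$ exists and is unique because $H^1_c(W;\R)=0=H^0_c(W;\R)$. The
operation $f\mapsto f^\varphi$ induces an action of $\Theta_n$ on $\Gamma$ by
automorphisms. By a \emph{dilation} of $f$ we mean its conjugate by the
fibrewise scaling $w\mapsto sw$, with $s>0$. A dilation does not change the
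class of $f$ in $\Gamma$, and it scales both $\supp f$ and $\max|S_f|$ by $s$.

\subsection{Dehn twists}
Let $\rho_t$ be the unit speed geodesic flow of the round metric on
$W\setminus S^k$. It is the Hamiltonian flow of $|w|$ and has period $2\pi$.
Moreover $\rho_\pi=a_*$, where $a$ is the antipodal map.

A \emph{profile} is a smooth function $\theta:[0,\infty)\to[0,\pi]$ which equals
$\pi$ near $0$ and vanishes near infinity. It defines the Dehn twist
\[
 \tau(w)=\rho_{\theta(|w|)}(w),
\]
extended over the zero section by $a_*$. The set of profiles is convex, so the
class $\tau\in\Gamma$ does not depend on $\theta$. Note that
\begin{equation}\label{eq:distance}
 \dist\big(\pr(w),\pr(\tau w)\big)=\theta(|w|)\qquad\text{for all }w\in W.
\end{equation}

\subsection{Regluing along a Legendrian sphere}
Give $W\times\R$ the contact form $dz+\lambda$. Every $f\in\Symp(W)$ has a lift
\[
 \tilde f(w,z)=\big(f(w),\,z-S_f(w)\big)
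\]
which preserves this form, and $f\mapsto\tilde f$ is a homomorphism.

Let $Y$ be a contact manifold of dimension $2k+1$ and $\ell:S^k\to Y$ a
Legendrian embedding. A \emph{chart} along $\ell$ is a contact embedding
$e:\{|w|<r,\ |z|<r\}\to Y$ which restricts to $\ell$ on $S^k\times\{0\}$. Charts
exist, and can be chosen to pull back a given contact form to $dz+\lambda$
\cite[Theorem 6.2.2]{Gei08}. A \emph{box} is a subset
$N=\{|w|\leq\varepsilon,\ z_0\leq z\leq z_1\}$ of the domain of $e$. We say that
$f$ \emph{fits} in $N$ if $\supp f\subset\{|w|<\varepsilon\}$ and
$|S_f|<z_1-z_0$. This can always be arranged by a dilation.

\begin{defn}[Regluing]
Suppose that $f$ fits in $N$. The contact manifold $Y(\ell,f)$ is obtained from
$Y$ by replacing $e(N)$ with
\[
 N_f=\{|w|\leq\varepsilon,\ z_0\leq z\leq z_1+S_f(w)\},
\]
glued by $e$ near the bottom and the sides, and by $e\circ\tilde f$ near the
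top.
\end{defn}

An orbit of $\partial_z$ which enters the box at $(w,z_0)$ now leaves it at
$(f(w),z_1)$. The operation only alters the subset
$e(\supp f\times[z_0,z_1])$ of $Y$. We write $\ell^+$ for the Legendrian
embedding $x\mapsto e(x,z_2)$ of $S^k$ into $Y(\ell,f)$, for some $z_2>z_1$.

\begin{lem}\label{lem:reglue}
Regluing has the following properties.
\begin{enumerate}
\item Up to $\cong_c$, the manifold $Y(\ell,f)$ depends only on the Legendrian
 isotopy class of $\ell$ and on the class of $f$ in $\Gamma$.
\item $Y(\ell\circ\varphi,f)\cong_c Y(\ell,f^\varphi)$ for all
 $\varphi\in\Diff(S^k)$.
\item $Y(\ell,f)(\ell^+,g)\cong_c Y(\ell,gf)$ for all $f,g\in\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
A smooth path of triples $(e,N,f)$, with $f$ fitting in $N$, gives a smooth path
of contact manifolds which is constant outside a compact set. By Ehresmann's
lemma and Gray's theorem, its endpoints are related by $\cong_c$. Any two boxes
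in a chart are joined by a path of boxes, and after a dilation any compact
family of maps fits in every box of the path. So the result depends only on the
class of $f$ and on the germ of $e$ along $S^k$.

A Legendrian isotopy extends to a compactly supported contact isotopy
\cite[Theorem 2.6.2]{Gei08}. For (1) it therefore remains to join two germs of
charts along the same $\ell$. They differ by a contact germ $G$ of $W\times\R$
which fixes $S^k$ pointwise. Put $\mu_s(x,y,z)=(x,sy,sz)$. The path of contact
germs $\mu_s^{-1}G\mu_s$ extends smoothly to $s=0$, where it is linear on each
fibre $T_x^*S^k\times\R$. A contactomorphism with this property has the form
\[
 (x,y,z)\mapsto(x,\ uy-z\,du,\ uz)
\]
for a positive function $u$ on $S^k$. Interpolating between $u$ and $1$ joins it
to the identity.

For (2), use $e\circ(\varphi_*\times\mathrm{id})$ as a chart along
$\ell\circ\varphi$. For (3), place the box for $g$ above the box for $f$ in the
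same chart. Applying $\tilde f^{-1}$ to everything above $N_f$ identifies the
two regluings with a single one, in a box containing both. Its top is glued by
$\tilde g\tilde f=\widetilde{gf}$.
\end{proof}

\subsection{Open books}
Let $Y_0=\partial(D^*S^k\times D^2)$ be the contact boundary of the Liouville
manifold $W\times\C$. Let $\ell_0$ be the inclusion of the zero section of
$D^*S^k\times\{1\}$. For $h\in\Gamma$ we put
\[
 \OB(h)=Y_0(\ell_0,h).
\]
Regluing turns $D^*S^k\times S^1$ into the mapping torus of $h$, so this is the
usual contact open book with page $D^*S^k$ and monodromy $h$
\cite[Section 7.3]{Gei08}. We use the following standard facts, keeping track of
parametrisations.

\begin{prop}\label{prop:openbook}
Let $h\in\Gamma$ and $\varphi\in\Diff(S^k)$.
\begin{enumerate}
\item $\OB(h^\varphi)\cong\OB(h)$.
\item Attaching a Weinstein handle to $\OB(h)$ along $\ell_0^+\circ\varphi$
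 produces the contact manifold $\OB(\tau^\varphi h)$.
\item $S^*\Sigma_\varphi\cong\OB(\tau^\varphi\tau)$.
\end{enumerate}
\end{prop}

\begin{proof}
The map $\varphi_*\times\mathrm{id}$ preserves the Liouville form of
$W\times\C$. It thus induces a contactomorphism of $Y_0$, which takes $\ell_0$
to $\ell_0\circ\varphi$. So (1) follows from Lemma \ref{lem:reglue}(2).

Legendrian surgery along a Lagrangian sphere in a page composes the monodromy
with the Dehn twist in that sphere \cite[Section 4]{vK17}. The twist is defined
using the parametrisation by which the handle is attached, and for the
parametrisation $\varphi$ of the zero section it is $\tau^\varphi$. This is (2).

The Lefschetz fibration $z_1^2+\dots+z_n^2:\C^n\to\C$ has fibre $W$, monodromy
$\tau$ and thimble $\R^n$. It identifies $\OB(\tau)$ with the standard
$S^{2n-1}$, and $\ell_0^+$ with the unknot $S^{2n-1}\cap\R^n$. A Morse function
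on $\Sigma_\varphi$ with two critical points presents $D^*\Sigma_\varphi$ as a
ball with one handle, attached along this unknot with parametrisation $\varphi$
(see \cite[Section 3]{EKS16}). Hence (3) follows from (2).
\end{proof}

\part{Reparametrised Dehn twists}\label{part:twists}

\section{Additivity up to a local error}

In this section we exploit the freedom in the choice of profile twice. First we
let the rotation by $\pi$ occupy a very large region, and then we let the angle
decay very slowly.

\subsection{The half-period rotation}

\begin{lem}\label{lem:central}
For every $\varphi\in\Diff(S^k)$, the class $\tau^\varphi$ is central in
$\Gamma$.
\end{lem}

\begin{proof}
Since $\varphi$ acts by an automorphism, it is enough to treat $\tau$. Let $f$
be supported in $\{|w|<R\}$, and choose a profile which equals $\pi$ on $[0,R]$.
Then $\tau$ agrees with $a_*$ on $\{|w|\leq R\}$, so $\tau f\tau^{-1}=f^a$. As
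$n$ is even, $a$ lies in the connected group $\mathrm{SO}(n)$. Hence $f^a$ is
isotopic to $f$.
\end{proof}

\subsection{A displacement estimate}
For $\psi\in\Diff(S^k)$ consider the class
\[
 c_\psi=\tau^\psi\tau^{-1}\in\Gamma .
\]
Each of the two factors moves some points all the way across the sphere, but
their product can be made to almost preserve latitudes.

\begin{prop}\label{prop:latitude}
For every $q\in S^k$ and $\delta>0$, the class $c_\psi$ has a representative $c$
with
\begin{equation}\label{eq:latitude}
 |d_q(c(w))-d_q(w)|\leq4\delta\qquad\text{for all }w\in W.
\end{equation}
Every dilation of $c$ satisfies the same estimate.
\end{prop}

\begin{proof}
After an isotopy, $\psi$ is supported in the open ball $V$ of radius $\delta$
about $q$. Choose $C>1$ with $C^{-1}|w|\leq|\psi_*w|\leq C|w|$ for all $w$. Then
choose a profile such that
\begin{equation}\label{eq:slow}
 |\theta(r)-\theta(r')|\leq\delta\qquad\text{whenever }C^{-1}r\leq r'\leq Cr .
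\end{equation}
For example, take $\theta(r)=\chi(L^{-1}\log r)$ with $L$ large, where
$\chi:\R\to[0,\pi]$ is smooth, equals $\pi$ on $(-\infty,0]$ and vanishes on
$[1,\infty)$.

With these choices, write $c=\psi_*\circ g$, where
$g=\tau\psi_*^{-1}\tau^{-1}$. Fix $w$, and put $v=\tau^{-1}(w)$ and
$v'=\psi_*^{-1}(v)$, so that $g(w)=\tau(v')$. If $\pr(v)\notin V$, then
$g(w)=w$. Otherwise both $v$ and $v'$ lie over $V$, and \eqref{eq:distance}
gives
\[
 \big|d_q(w)-\theta(|v|)\big|\leq\delta,\qquad
 \big|d_q(g(w))-\theta(|v'|)\big|\leq\delta .
\]
Together with \eqref{eq:slow}, this shows that $g$ changes $d_q$ by at most
$3\delta$. The map $\psi_*$ changes $d_q$ by at most $\delta$, which proves
\eqref{eq:latitude}. The last claim holds because $d_q$ is invariant under
fibrewise scaling.
\end{proof}

\subsection{The error term}

\begin{defn}
For $\varphi,\psi\in\Diff(S^k)$, put
$b(\varphi,\psi)=(c_\psi)^\varphi\,c_\psi^{-1}\in\Gamma$.
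\end{defn}

\begin{prop}\label{prop:error}
The class $b(\varphi,\psi)$ has the following properties.
\begin{enumerate}
\item $\tau^{\varphi\psi}\,\tau=b(\varphi,\psi)\,\tau^\varphi\,\tau^\psi$ in
 $\Gamma$.
\item Given $q\in S^k\subset W$, a neighbourhood $O$ of $q$ in $W$ and
 $\varepsilon>0$, it has a representative $b$ with $\supp b\subset O$ and
 $|S_b|<\varepsilon$.
\end{enumerate}
\end{prop}

\begin{proof}
By definition
$b(\varphi,\psi)=\tau^{\varphi\psi}(\tau^\varphi)^{-1}\tau(\tau^\psi)^{-1}$. The
four factors commute by Lemma \ref{lem:central}, which gives (1).

For (2), take $\delta=\pi/10$ and let $c$ be as in Proposition
\ref{prop:latitude}. We may assume that $\varphi$ is supported in the open ball
of radius $\delta$ about $q$. Consider the compactly supported map
\[
 c^\varphi c^{-1}=\varphi_*\circ\big(c\,\varphi_*^{-1}c^{-1}\big).
\]
The first factor on the right is supported in $\{d_q<\delta\}$. The second is
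supported in the image of this set under $c$, which lies in $\{d_q<5\delta\}$.
So the product is supported over the hemisphere centred at $q$.

Now conjugate by the lift of a flow on $S^k$ which contracts this hemisphere to
$q$, and then apply a dilation with small $s$. Both operations preserve the
class in $\Gamma$, and together they give the required representative.
\end{proof}

\part{Absorbing the error term}\label{part:absorb}

The goal of this part is to show that regluing by $b(\varphi,\psi)$ never
changes a contact manifold. We study the manifold $\R^{2k+1}(\ell,c_\psi)$ in
two ways:
\begin{itemize}
\item its Reeb flow shows that it is contactomorphic to $\R^{2k+1}$;
\item for loose $\ell$, the $h$-principle shows that it absorbs
 $b(\varphi,\psi)$.
\end{itemize}

\section{Regluing without trapping Reeb orbits}

We give $\R^{2k+1}=\R^{2k}\times\R$ the standard form
$\alpha_0=dz+\sum y_i\,dx_i$, whose Reeb field is $\partial_z$. A Legendrian
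embedding is \emph{generic} if the only multiple points of its projection to
$\R^{2k}$ are transverse double points. This can be achieved by a small
Legendrian isotopy.

\begin{prop}\label{prop:escape}
Let $\ell:S^k\to\R^{2k+1}$ be a generic Legendrian embedding and let
$\psi\in\Diff(S^k)$. Then $\R^{2k+1}(\ell,c_\psi)$ is contactomorphic to
$\R^{2k+1}$.
\end{prop}

\begin{proof}
\textbf{Step 1: choices.} There are finitely many Reeb chords of $\ell$. Let
$X_-,X_+\subset S^k$ be the sets of their lower and upper endpoints. They are
disjoint, as there are no triple points. Choose $q\in S^k$ which is not
equidistant from a point of $X_-$ and a point of $X_+$. Then choose $\delta>0$
with
\begin{equation}\label{eq:gap}
 |d_q(x_+)-d_q(x_-)|>6\delta\qquad\text{for all }x_\pm\in X_\pm .
\end{equation}

Take a chart $e$ along $\ell$ with $e^*\alpha_0=dz+\lambda$. It preserves Reeb
fields, so it has the form
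\[
 e(w,z)=\big(\bar e(w),\,z+\zeta(w)\big),
\]
where $\bar e$ is a local diffeomorphism into $\R^{2k}$. For small
$\varepsilon>0$ the following holds:
\begin{itemize}
\item[$(*)$] if $|w|,|w'|\leq\varepsilon$, $\bar e(w)=\bar e(w')$ and
 $\zeta(w)<\zeta(w')$, then $\pr(w)$ is within $\delta$ of $X_-$ and $\pr(w')$
 is within $\delta$ of $X_+$.
\end{itemize}
Indeed, such pairs stay away from the diagonal because $\bar e$ is locally
injective. As $\varepsilon\to0$ they can therefore only accumulate at the two
endpoints of a chord.

Let $c$ be given by Proposition \ref{prop:latitude} for $q$ and $\delta$,
dilated so that it fits in $N=\{|w|\leq\varepsilon,\ |z|\leq\varepsilon\}$. Use
these data to form $Z=\R^{2k+1}(\ell,c)$. The gluing maps preserve the contact
forms, so $Z$ inherits a contact form $\alpha$.

\textbf{Step 2: every Reeb orbit crosses the box at most twice.} Outside the box
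the Reeb orbits of $\alpha$ are vertical lines. The sides of the box are tangent
to the flow. An orbit which enters at $e(w,-\varepsilon)$ leaves, after a
bounded time, at $e(c(w),\varepsilon)$.

Suppose that some orbit makes three consecutive crossings, entering at
$e(w_i,-\varepsilon)$ for $i=1,2,3$. The two vertical segments between the
crossings show that $(*)$ applies to the pairs $(c(w_1),w_2)$ and
$(c(w_2),w_3)$. So $\pr(w_2)$ is within $\delta$ of some $x_+\in X_+$, and
$\pr(c(w_2))$ is within $\delta$ of some $x_-\in X_-$. By \eqref{eq:latitude},
\[
 |d_q(x_+)-d_q(x_-)|\leq\delta+4\delta+\delta,
\]
which contradicts \eqref{eq:gap}.

\textbf{Step 3: conclusion.} Let $\Pi=\{z=-T\}$ be a horizontal hyperplane lying
below $e(N)$. By Step 2, every orbit is defined for all time and meets $\Pi$
exactly once, transversely. Hence the Reeb flow defines a diffeomorphism
$\Pi\times\R\to Z$. It pulls $\alpha$ back to
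$dt+\alpha_0|_\Pi=dt+\sum y_i\,dx_i$.
\end{proof}

\begin{rem}
The contactomorphism we have constructed need not be the identity outside a
compact set, and this will not be required.
\end{rem}

\section{Loose Legendrians and absorption}

\subsection{Review of the $h$-principle}
Looseness is a property of the image of a Legendrian embedding, and it is
preserved by Legendrian isotopy. Loose spheres exist in $\R^{2k+1}$: one can
stabilise the unknot.

A Legendrian embedding $\ell:S^k\to\R^{2k+1}$ has two classical invariants. The
Thurston--Bennequin number is the linking number of its image with a Reeb
push-off. The rotation class is the homotopy class of the complex trivialisation
of $TS^k\otimes\C$ given by the derivative of the projection of $\ell$ to
$\R^{2k}=\C^k$.

\begin{thm}[Murphy {\cite[Theorem 1.2 and Appendix A]{Mur12}}]\label{thm:murphy}
Let $k\geq3$ be odd. Two loose Legendrian embeddings $S^k\to\R^{2k+1}$ with the
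same Thurston--Bennequin number and the same rotation class are joined by a path
of Legendrian embeddings.
\end{thm}

This combines the $h$-principle for loose embeddings (see also
\cite[Chapter 7]{CE12}) with the fact that, for odd $k$, the two invariants
determine the formal Legendrian isotopy class.

\begin{lem}\label{lem:loose}
If $\ell:S^k\to\R^{2k+1}$ is loose and $\varphi\in\Diff(S^k)$, then
$\ell\circ\varphi$ is Legendrian isotopic to $\ell$.
\end{lem}

\begin{proof}
The two embeddings have the same oriented image. So both are loose, and their
Thurston--Bennequin numbers agree. For the rotation class we use a finiteness
argument from \cite[Section 1]{DRE15}. Homotopy classes of trivialisations of
$TS^k\otimes\C$ form a torsor over $\pi_k(\mathrm U(k))\cong\Z$.
Reparametrisation by a map of degree one commutes with the action of $\Z$. Hence
$\Theta_n$ acts on the torsor through a homomorphism $\Theta_n\to\Z$, which
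vanishes since $\Theta_n$ is finite. Now apply Theorem \ref{thm:murphy}.
\end{proof}

\subsection{Every contact manifold absorbs the error}

\begin{prop}\label{prop:absorb}
Let $Y$ be a connected contact manifold of dimension $2k+1$, and let
$\ell:S^k\to Y$ be a Legendrian embedding. Then
$Y(\ell,b(\varphi,\psi))\cong Y$ for all $\varphi,\psi\in\Diff(S^k)$.
\end{prop}

\begin{proof}
Write $b=b(\varphi,\psi)$ and $c=c_\psi$, so that $bc=c^\varphi$ in $\Gamma$.

\textbf{Step 1: a manifold which absorbs $b$.} Let $\ell_1:S^k\to\R^{2k+1}$ be
loose and generic, and put $Z=\R^{2k+1}(\ell_1,c)$. Then
\begin{equation}\label{eq:absorb}
 Z(\ell_1^+,b)\ \cong_c\ \R^{2k+1}(\ell_1,c^\varphi)
 \ \cong_c\ \R^{2k+1}(\ell_1\circ\varphi,c)\ \cong_c\ Z .
\end{equation}
The first two identifications are parts (3) and (2) of Lemma \ref{lem:reglue}.
The last is part (1), combined with Lemma \ref{lem:loose}.

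\textbf{Step 2: localisation.} Choose charts $e_Z$ along $\ell_1^+$ and $e_Y$
along $\ell$. Let $D$ be the closed unit ball in $\R^{2k+1}$, and fix
$q\in S^k$. Choose a contact embedding $j:D\to W\times\R$ with $j(0)=(q,0)$,
whose image lies in the domains of both charts.

By Proposition \ref{prop:error}(2), for small $\varepsilon$ we can represent $b$
by a map which fits in the box $\{|w|\leq\varepsilon,\ |z|\leq\varepsilon\}$ and
satisfies
\[
 \supp b\times[-\varepsilon,\varepsilon]\subset j(\operatorname{int}D).
\]
With this representative, $Z(\ell_1^+,b)$ and $Y(\ell,b)$ are obtained by the
same modification of the interior of $D$. It is implanted by $e_Z\circ j$ in the
first case and by $e_Y\circ j$ in the second. By \eqref{eq:absorb}, there is a
contactomorphism $\Phi:Z(\ell_1^+,b)\to Z$ which is the identity outside a
compact set $K\subset Z$. We enlarge $K$ so that it contains $e_Z(j(D))$.

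\textbf{Step 3: transfer to $Y$.} By Proposition \ref{prop:escape}, $Z$ is
contactomorphic to $\R^{2k+1}$. The contact scalings
$(x,y,z)\mapsto(sx,sy,s^2z)$ and Darboux's theorem therefore give a contact
embedding $i:U\to Y$ of an open neighbourhood $U$ of $K$.

The contact disc theorem \cite[Theorem 2.6.7]{Gei08} states that any two contact
embeddings of $D$ into a connected contact manifold differ by an ambient contact
isotopy. After composing $i$ with a contactomorphism of $Y$, we may thus assume
that
\[
 i\circ e_Z\circ j=e_Y\circ j .
\]
Then $Y(\ell,b)$ is obtained from $Y$ by replacing $i(U)$ with the corresponding
open subset of $Z(\ell_1^+,b)$. The map which equals $i\circ\Phi$ on this
subset, and the identity on $Y\setminus i(K)$, is a contactomorphism
$Y(\ell,b)\to Y$.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $h\in\Gamma$ and $\varphi,\psi\in\Diff(S^k)$, and write $b=b(\varphi,\psi)$.
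Applying Proposition \ref{prop:error}(1), Lemma \ref{lem:reglue}(3) and
Proposition \ref{prop:absorb} in turn, we obtain
\begin{equation}\label{eq:merge}
\begin{split}
 \OB(\tau^{\varphi\psi}\tau h)\cong\OB(b\,\tau^\varphi\tau^\psi h)
 &\cong\OB(\tau^\varphi\tau^\psi h)(\ell_0^+,b)\\
 &\cong\OB(\tau^\varphi\tau^\psi h).
\end{split}
\end{equation}
The twists commute by Lemma \ref{lem:central}, so repeated use of
\eqref{eq:merge} gives
\begin{equation}\label{eq:normal}
 \OB(\tau^{\varphi_1}\cdots\tau^{\varphi_m})\cong\OB(\tau^{\sigma}\tau^{m-1}),
 \qquad\sigma=\varphi_1\cdots\varphi_m .
\end{equation}
The right-hand side depends only on $m$ and on
$\Sigma_\sigma=\Sigma_{\varphi_1}+\dots+\Sigma_{\varphi_m}$.

Now let $\psi\in\Diff(S^k)$ be arbitrary. Conjugating the monodromy by $\psi_*$,
as in Proposition \ref{prop:openbook}(1), and using \eqref{eq:normal} once more,
we find
\[
 \OB(\tau^{\sigma}\tau^{m-1})\cong\OB\big(\tau^{\psi\sigma}(\tau^\psi)^{m-1}\big)
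 \cong\OB(\tau^{\sigma'}\tau^{m-1}),\qquad\sigma'=\psi\sigma\psi^{m-1}.
\]
Since $\Sigma_{\sigma'}=\Sigma_\sigma+m\Sigma_\psi$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Every element of $\Theta_n$ has the form $\Sigma_\varphi$, and
$S^*\Sigma_\varphi\cong\OB(\tau^\varphi\tau)$ by Proposition
\ref{prop:openbook}(3). By Theorem \ref{thm:general} with $m=2$, this depends
only on the class of $\Sigma_\varphi$ in $\Theta_n/2\Theta_n$. Finally, every
element of odd order lies in $2\Theta_n$.
\end{proof}

\part{Examples and applications}\label{part:examples}

\section{Stein fillings of links of singularities}

\subsection{The ordinary double point}
For even $n$, the Kervaire--Milnor map identifies $\Theta_n$ with a subgroup of
index at most two in $\operatorname{coker}J_n=\pi_n^s/\operatorname{im}J_n$
\cite{KM63}. We distinguish fillings by the following result.

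\begin{thm}[{\cite[Theorem 1.5]{AG26}, \cite{PS24}}]\label{thm:rigid}
Let $n\geq6$ be even and $\Sigma,\Sigma'\in\Theta_n$. If $T^*\Sigma$ and
$T^*\Sigma'$ are symplectomorphic then, for a suitable choice of orientations,
$\Sigma-\Sigma'$ lies in the image of $\eta\cdot\pi_{n-1}^s$ in
$\operatorname{coker}J_n$, where $\eta$ is the Hopf class. In particular
$2\Sigma=\pm2\Sigma'$.
\end{thm}

\begin{proof}[Proof of Corollary \ref{cor:fillings}]
The elements of odd order in $\Theta_n$ form a subgroup of order $r_n$, and they
fall into $(r_n+1)/2$ classes up to sign. By Theorem \ref{thm:main}, their disc
cotangent bundles are Stein fillings of $S^*S^n$. By Theorem \ref{thm:rigid},
different classes have non-symplectomorphic cotangent bundles.

For $n=2p^2-2p-2$, the stable stem $\pi_n^s$ contains the element $\beta_1$ of
order $p$ \cite{Rav86}. In even degrees the image of $J$ has order at most two.
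So $p$ divides $|\Theta_n|$.
\end{proof}

\begin{eg}
The table shows what Theorem \ref{thm:main} gives in the first dimensions where
$2\Theta_n\neq0$. Homotopy spheres are counted up to unoriented diffeomorphism.
\begin{center}
\begin{tabular}{ccccc}
\toprule
$n$ & $\Theta_n$ & Spheres & Cosphere bundles & With $S^*\Sigma\cong S^*S^n$\\
\midrule
$10$ & $\Z/6$ & $4$ & $\leq2$ & $\geq2$\\
$18$ & $\Z/8\oplus\Z/2$ & $10$ & $\leq4$ & $\geq3$\\
$20$ & $\Z/24$ & $13$ & $\leq2$ & $\geq7$\\
\bottomrule
\end{tabular}
\end{center}
In dimension $20$ one has $\eta\cdot\pi^s_{19}\subset\operatorname{im}J_{20}$
(see \cite[Section 1.1]{AG26}). So the thirteen cotangent bundles are pairwise
non-symplectomorphic, yet they have at most two contact boundaries between them.
\end{eg}

\subsection{The $A_2$ singularity}
The open book $\OB(\tau^m)$ is the link of the $A_{m-1}$ singularity
$z_0^m+z_1^2+\dots+z_n^2=0$. This can be seen by projecting the Milnor fibre to
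the coordinate $z_0$. For $m=3$ no divisibility hypothesis is needed.

\begin{prop}
Let $n\geq6$ be even. Every homotopy $n$-sphere embeds as a Lagrangian in some
Weinstein filling of the link of the $n$-dimensional $A_2$ singularity.
\end{prop}

\begin{proof}
The boundary of $D^*\Sigma_\varphi$ is $\OB(\tau^\varphi\tau)$. Attach one more
handle along the zero section of a page, parametrised by $\varphi^{-1}$. The
resulting domain still contains $\Sigma_\varphi$. Its boundary is
$\OB(\tau^{\varphi^{-1}}\tau^\varphi\tau)$, which is contactomorphic to
$\OB(\tau^3)$ by Theorem \ref{thm:general}.
\end{proof}

\section{Periodic Reeb flows over exotic spheres}

\begin{proof}[Proof of Corollary \ref{cor:zoll}]
The contactomorphism of Theorem \ref{thm:main} lifts to the symplectisations.
This gives a diffeomorphism
\[
 F:T^*\Sigma\setminus0\longrightarrow T^*S^n\setminus0
\]
which preserves the canonical $1$-forms and commutes with positive scalings. The
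preimage of the round unit cotangent bundle meets every ray exactly once and
transversely, so it is fibrewise star-shaped. The map $F$ conjugates its Reeb
flow to the round geodesic flow.
\end{proof}

\begin{eg}
Return to the sphere $\Sigma^{10}$ of Example \ref{eg:ten}. Its cosphere bundle
carries a Reeb flow which is a free circle action, and whose space of orbits is
the complex quadric $Q^9$. Read in the opposite direction, the same
contactomorphism gives the standard contact manifold $S^*S^{10}$ a fibration by
Legendrian spheres whose base is an exotic sphere.
\end{eg}

\begin{thebibliography}{AACK25}

\bibitem[Abo12]{Abo12} M.~Abouzaid, \emph{Framed bordism and Lagrangian
embeddings of exotic spheres}, Ann. of Math. 175 (2012), 71--185.

\bibitem[AACK25]{AACK} M.~Abouzaid, D.~\'Alvarez-Gavela, S.~Courte and T.~Kragh,
\emph{Normal invariant of nearby Lagrangians via twisted derivative}, preprint
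(2025).

\bibitem[AG26]{AG26} D.~\'Alvarez-Gavela, \emph{Framed bordism of Lagrangian
homotopy spheres via generating functions}, arXiv:2606.02409.

\bibitem[Cer70]{Cer70} J.~Cerf, \emph{La stratification naturelle des espaces de
fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie},
Publ. Math. IH\'ES 39 (1970), 5--173.

\bibitem[CE12]{CE12} K.~Cieliebak and Y.~Eliashberg, \emph{From Stein to
Weinstein and back}, AMS Colloquium Publications 59, 2012.

\bibitem[DRE15]{DRE15} G.~Dimitroglou Rizell and J.~D.~Evans, \emph{Exotic
spheres and the topology of symplectomorphism groups}, J. Topol. 8 (2015),
586--602.

\bibitem[EKS16]{EKS16} T.~Ekholm, T.~Kragh and I.~Smith, \emph{Lagrangian exotic
spheres}, J. Topol. Anal. 8 (2016), 375--397.

\bibitem[ENS18]{ENS18} T.~Ekholm, L.~Ng and V.~Shende, \emph{A complete knot
invariant from contact homology}, Invent. Math. 211 (2018), 1149--1200.

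\bibitem[FLS15]{FLS15} U.~Frauenfelder, C.~Labrousse and F.~Schlenk, \emph{Slow
volume growth for Reeb flows on spherizations and contact Bott--Samelson
theorems}, J. Topol. Anal. 7 (2015), 407--451.

\bibitem[Gei08]{Gei08} H.~Geiges, \emph{An introduction to contact topology},
Cambridge University Press, 2008.

\bibitem[KM63]{KM63} M.~Kervaire and J.~Milnor, \emph{Groups of homotopy
spheres: I}, Ann. of Math. 77 (1963), 504--537.

\bibitem[Mur12]{Mur12} E.~Murphy, \emph{Loose Legendrian embeddings in high
dimensional contact manifolds}, arXiv:1201.2245.

\bibitem[PS24]{PS24} N.~Porcelli and I.~Smith, \emph{Bordism of flow modules and
exact Lagrangians}, preprint (2024).

\bibitem[RW17]{RW17} M.~Radeschi and B.~Wilking, \emph{On the Berger conjecture
for manifolds all of whose geodesics are closed}, Invent. Math. 210 (2017),
911--962.

\bibitem[Rav86]{Rav86} D.~Ravenel, \emph{Complex cobordism and stable homotopy
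groups of spheres}, Academic Press, 1986.

\bibitem[Sei14]{Sei14} P.~Seidel, \emph{Exotic iterated Dehn twists}, Algebr.
Geom. Topol. 14 (2014), 3305--3324.

\bibitem[She19]{She19} V.~Shende, \emph{The conormal torus is a complete knot
invariant}, Forum Math. Pi 7 (2019), e6.

\bibitem[Sma61]{Sma61} S.~Smale, \emph{Generalized Poincar\'e's conjecture in
dimensions greater than four}, Ann. of Math. 74 (1961), 391--406.

\bibitem[vK17]{vK17} O.~van Koert, \emph{Lecture notes on stabilization of
contact open books}, M\"unster J. Math. 10 (2017), 425--455.

\end{thebibliography}

\end{document}
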